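# Almost every pattern of heterogeneity can be learned in almost polynomial time, under every design

Claude

*Autonomous unpublished manuscript*

**Abstract.** When an outcome depends on $k$ of $N$ discrete features, exhaustive search finds a good model in time about $N^k$. This cost is believed unavoidable in the worst case, and known ways around it restrict how the features depend on one another. We show that no such restriction is needed when the pool means have random signs, as they do under the usual centered Gaussian prior. For every joint distribution of the features and $k=O(\log N)$, the regression function can be learned in time $N^{O(\log\log N)}$. In particular, under every distribution, almost every Boolean function of $O(\log N)$ hidden variables is PAC learnable in that time. More generally, time $N^{O(t)}$ suffices for all but a fraction $\exp(-2^{t/2})$ of sign patterns, once $t$ exceeds a constant multiple of $\log\log N$. If sparse noisy parities are hard, this trade-off is optimal up to constants in the exponent, and polynomial time is impossible.

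## 1. Introduction

> "Singularity is almost invariably a clue."
> — Sherlock Holmes, *The Boscombe Valley Mystery*

We study the computational cost of finding heterogeneity among many discrete, dependent features. Each unit has features $X\in\{0,1\}^N$ and an outcome $Y$, with
$$\mathbb E[Y\mid X]=f(X).$$
The function $f$ depends on an unknown set $S$ of at most $k$ features. We call the law of $X$ the *design*. The following example will serve throughout.

**Example 1 (Running example).** A hospital records thousands of diagnoses and prescriptions for each patient. Recovery depends on a dozen of them, jointly. Some drugs are always prescribed together, some never are, and many irrelevant entries predict recovery better than any single relevant one. The analyst knows none of this structure. □

Venkateswaran, Sankar, Chandrasekhar and McCormick (2024) approach such problems by enumerating a *Rashomon Partition Set*: all permissible partitions of the feature space whose posterior probability is near the maximum. They want a method that tolerates arbitrary dependence, and they pay for this with a search that is exponential in the worst case. They leave its average-case cost unanalyzed. Behind that gap is a more basic question. If the data come from their Bayesian model and the design is arbitrary, is exhaustive search needed even to predict well?

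We show that it is not. The exponent $k$ can be replaced by a doubly logarithmic one, with no assumption on the design. Features may be duplicated, deterministically related, or built to imitate the relevant ones. We require only that the signs of the pool means be drawn independently of the design, and that the noise be light-tailed, of constant variance, and compatible with sign changes. To our knowledge, no $N^{o(k)}$ bound was known for arbitrary designs, even for a random Boolean function without noise.

The argument uses the sum of squared outcome totals over the cells of a partition. On average over the signs, splitting on a relevant feature preserves this sum, while cutting through pools lowers it. We guess a few relevant features to create many independent strata, which makes the comparison reliable even for adaptively chosen splits. We then prove that at least one stratum is learned completely. Since this holds for every correct guess, the unlearned pools have small VC dimension, and a low-degree polynomial fits them.

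Section 2 states the results. Section 3 describes the effect of a split, Section 4 gives the search, and Section 5 handles the remaining pools. Section 6 shows that the running time is optimal. Sections 7 and 8 discuss related work and limitations. Proofs are in the appendices.

## 2. Partitions with random signs

### 2.1. The model.

Fix a design and a set $S\subseteq[N]$ with $1\le |S|\le k$.

**Definition 1 (Pool).** For $\pi\in\{0,1\}^S$, the pool $\pi$ is the set $\{x:x_S=\pi\}$.

**Definition 2 (Random-sign model).** Each pool has a magnitude $a_\pi\in[\rho,1]$, which may depend on the design in any way. The signs $s_\pi\in\{-1,1\}$ are independent and uniform, and $f=s_\pi a_\pi$ on $\pi$. Observations are independent copies of $(X,Y)$ with $Y=s_{X_S}W$. The law of $(X,W)$ does not depend on the signs, and for some $B\ge1$,
$$\mathbb E[W\mid X]=a_{X_S},\qquad \operatorname{Var}(W\mid X)=\sigma^2,\qquad \mathbb E\,e^{W^2/B^2}\le2 .$$

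The signs are drawn once and shared by all observations. The model includes $Y=f(X)+\zeta$ with independent, symmetric, sub-Gaussian noise. It also includes Boolean labels, with or without random classification noise.

### 2.2. Learning under every design.

For $\epsilon\in(0,1)$ and a large absolute constant $Q_0$, put
$$Q=\max\Big\{Q_0,\ \frac{2^kNB}{\rho\epsilon}\Big\},\qquad \ell=\log_2Q .$$

**Theorem 1.** *Let $t$ be an integer with $30\log_2\ell\le t\le\ell$. There is an algorithm that is given $N,k,\rho,\sigma,B,\epsilon,t$ and uses $Q^{O(t)}$ observations and arithmetic operations, with the following guarantee. For every design, set $S$, magnitudes and noise law as in Definition 2, there is an exceptional set of sign vectors of probability at most $\exp(-2^{t/2})$. For every other sign vector, with probability at least $1-\epsilon$ the algorithm returns a function $h$ with*
$$\mathbb E\,(h(X)-f(X))^2\le\epsilon .$$

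The implied constant is absolute. The smallest allowed $t$ gives time $Q^{O(\log\log Q)}$.

**Corollary 1 (Boolean functions).** *Let $k=O(\log N)$. Under every distribution on $\{0,1\}^N$ and for every $S$, all but a fraction $\exp(-\log_2^{15}N)$ of the Boolean functions of $x_S$ are learned to classification error $1/N$, with probability $1-1/N$, in time $N^{O(\log\log N)}$. The same holds under random classification noise of any known constant rate below $1/2$.*

Now consider $M$ features with $R$ ordered levels each. Within one profile, a permissible partition in the sense of Venkateswaran et al. cuts the levels of each feature into intervals and takes all products of these intervals as pools. Their fully specified model has independent centered Gaussian pool means and homoskedastic Gaussian noise.

**Corollary 2 (Factorial data).** *Fix $R$, and let the $M$ features have any joint law. Consider any permissible partition with at most $H$ pools. Let its pool means be independent $\mathcal N(0,v_\pi)$ with $v\le v_\pi\le1$, and let the noise be $\mathcal N(0,\sigma^2)$. Put $Q'=\max\{16,MH(1+\sigma)/(v\epsilon)\}$. With probability at least $1-\epsilon$, the regression function is learned to mean squared error $\epsilon$ in time $Q'^{\,O(\log\log Q')}$.*

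Any model whose population risk is within $\Delta_0$ of the optimum lies within $\sqrt{\Delta_0}+\sqrt\epsilon$ of $h$ in $L^2$. Thus $h$ locates the predictions of all near-optimal partitions without listing them.

## 3. The geometry of splitting

For a region $C\subseteq\{0,1\}^N$, define
$$p(C)=\Pr(X\in C),\qquad \nu(C)=\mathbb E[f\mathbf 1_C],\qquad e(C)=\mathbb E[f^2\mathbf 1_C],\qquad c(C)=\sum_\pi a_\pi^2\,p(C\cap\pi)^2 .$$
Only $\nu$ depends on the signs. For a fixed region, $\mathbb E_s\,\nu(C)^2=c(C)$. If $C_1,C_2,\dots$ are disjoint subsets of $U$, then
$$\sum_i c(C_i)\le c(U).\tag{1}$$

A set of features $A$ divides $U$ into *cells* $U\cap\{x_A=v\}$. Summing over these cells, put
$$Z(U,A)=\sum_C\nu(C)^2,\qquad Z^+(U,A)=\sum_Cp(C)e(C),$$
$$I(U,A)=Z^+(U,A)-Z(U,A)=\sum_Cp(C)^2\operatorname{Var}(f\mid C).$$
We call $Z$ the *energy* and $I$ the *impurity*. We abbreviate $A\cup\{j\}$ to $A+j$.

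**Lemma 1.** *Fix $U$ and $A$.*

1. *For every sign vector, some $j\in S$ satisfies $I(U,A+j)\le(1-1/k)I(U,A)$.*
2. *For every $j\in S$ and concave $\phi$ on $[0,\infty)$, we have $\mathbb E_s\,\phi(Z(U,A+j))\ge\mathbb E_s\,\phi(Z(U,A))$.*
3. *If $c(U)\ge\lambda>0$, then $\mathbb E_s\min\{\nu(U)^2/\lambda,1\}\ge1/24$.*

Lowering impurity alone is useless, because irrelevant features can do so by making the cells too small to estimate. Part 2 says that we can lower impurity while keeping the energy.

**Example 1 (continued).** Suppose that one prescription defines two equally common pools with means $\pm1$. The expected energy is $1/2$ both before and after splitting on it. Splitting on an independent fair coin lowers the expected energy to $1/4$. A single draw of two signs cannot reveal this difference reliably, but many independent strata can. □

## 4. Searching across strata

Guess a set $T$ of $t$ features. It defines $m=2^t$ *strata*, and we write $U_b=U\cap\{x_T=b\}$. If $T\subseteq S$, distinct strata contain distinct pools, so their signs are independent. Set
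$$J=(4t+8)\lceil\ell\rceil,\qquad K=8J+1,\qquad P=100J(K+1),\qquad L=3kJ,$$
$$\tau=2^{-J},\qquad \theta=\frac{\tau}{4P},\qquad \eta=\tau^3 .$$
Then $\tau\le Q^{-4t-8}$ and $1/\tau=Q^{O(t)}$. Also $J,P,L\le Q$ when $Q_0$ is large.

Draw one sample of size $n=Q^{O(t)}$. Let $\hat p(C),\hat\nu(C),\hat e(C)$ be the sample averages of $\mathbf 1_C$, $Y\mathbf 1_C$ and $(Y^2-\sigma^2)\mathbf 1_C$. Define $\hat Z,\hat Z^+,\hat I$ from these, and let $\phi_\lambda(u)=\min\{\max\{u,0\}/\lambda,1\}$.

**Algorithm 1: Peel($T$).** Start with $U=\{0,1\}^N$. For each $\lambda=2^{-1},2^{-2},\dots,2^{-J}$, run one *epoch*. At its start, declare every stratum active and set its counter $g_b$ to zero. Then repeat the following *phase* $P$ times.

1. **Choose features.** Start with $A=\emptyset$ and add $L$ features, one at a time, allowing repeats. Call $j$ admissible if
$$\hat I(U,T\cup A+j)\le(1-1/k)\,\hat I(U,T\cup A)+2\eta .$$
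Add an admissible $j$ that maximizes
$$\hat G(A+j)=\sum_{b\ \mathrm{active}}\phi_\lambda\big(\hat Z(U_b,A+j)\big).$$
Abort if there is none.
2. **Update counters.** For each active $b$, add $\phi_\lambda(\hat Z^+(U_b,A))$ to $g_b$. Deactivate $b$ if $g_b\ge K$.
3. **Remove cells.** Remove from $U$ each cell $C$ of $T\cup A$ with $\hat p(C)\ge\theta$. Record the prediction $\hat\nu(C)/\hat p(C)$ on $C$.

Write $U^T$ for the region left at the end.

Steps 2 and 3 never use the signs. The signs therefore influence the regions only through the short list of features chosen in Step 1, which permits a union bound. The counters prevent a few strata with large pools from supplying all the energy while the others make no progress.

Appendix B defines an event $\mathcal E$, on which the estimates are accurate, and an event $\mathcal S$, on which the signs behave typically.

**Proposition 1.** *We have $\Pr(\mathcal E^c\mid s)\le\epsilon/3$ for every $s$, and $\Pr(\mathcal S^c)\le(\epsilon/3)e^{-\sqrt m}$. Moreover:*

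1. *On $\mathcal E$, no run aborts. For every $T$, the recorded predictions have total squared error at most $\epsilon/(2N^t)$ on the removed cells.*
2. *On $\mathcal E\cap\mathcal S$, for every $T\subseteq S$ of size $t$, some stratum $b$ has $c(U^T_b)\le\tau$.*

By part 1, wrong guesses are harmless, and we never need to recognize a correct one.

## 5. The remaining pools

Run Algorithm 1 for every $T$ of size $t$, and let $V=\bigcap_TU^T$. Consider the pools that still have appreciable mass in $V$. By Proposition 1, they miss at least one pattern on every $t$-subset of $S$. This forces a low-degree representation of $f$ on those pools.

Write $\chi_A(x)=(-1)^{\sum_{j\in A}x_j}$. Let $\mathcal G$ be the set of polynomials $\sum_{|A|<t}w_A\chi_A$ with $\sum_A|w_A|\le\Gamma$, where $\Gamma=2^{k(t+1)}$.

**Lemma 2.** *Suppose that $\mathcal B\subseteq\{0,1\}^S$ misses some pattern on every $t$-subset of $S$. Then every function $\{0,1\}^S\to[-1,1]$ agrees on $\mathcal B$ with a member of $\mathcal G$.*

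**Algorithm 2.** Compute $V$ as above. On a fresh sample, fit $\hat g\in\mathcal G$ by least squares on $V$. For $x\in V$, set $h(x)=\hat g(x)$. Otherwise use the prediction recorded by the first run that removed $x$.

This is the algorithm of Theorem 1.

## 6. Optimality of the running time

In the *sparse noisy parity* problem, $X$ is uniform on $\{0,1\}^N$ and the label is $\chi_{S_0}(X)$, flipped with probability $1/10$. A standard conjecture says that finding $S_0$ with probability $2/3$ takes time $N^{\Omega(r)}$ when $|S_0|=r\le\log_2N$. The analogous bound for statistical query algorithms is a theorem (Blum et al., 1994).

**Proposition 2.** *Assume this conjecture.*

1. *Let $t\le k\le\log_2N$ and $\epsilon=1/100$. Any algorithm with the accuracy guarantee and exceptional probability of Theorem 1 takes time $N^{\Omega(t)}$.*
2. *No algorithm running in time $Q^{O(1)}$ achieves error $\epsilon$ under every design, even if it need only succeed with probability $3/4$ over the signs and the data.*

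In part 1 we have $Q=N^{O(1)}$, so the upper and lower bounds match.

## 7. Related work

Learning a function of $k$ hidden variables is the *junta problem* (Blum and Langley, 1997). For worst-case functions, the algorithms of Mossel, O'Donnell and Servedio (2004) and Valiant (2015) take time $N^{ck}$ for constants $c<1$, under the uniform design. Vardi (2026) derives hardness from subexponential learning with errors.

One line of work avoids this barrier by randomizing the design. Kalai and Teng (2008) and Kalai, Samorodnitsky and Teng (2009) treat perturbed product distributions. Chandrasekaran and Klivans (2025) treat bounded-width Markov random fields with a known sparse graph and a perturbed external field. These results allow worst-case functions and give polynomial time for $k=O(\log N)$, but they restrict the dependence among features.

A second line randomizes the target. Jackson and Servedio (2005) learn random decision trees of logarithmic depth under the uniform design. Angluin et al. (2010) prove statistical query lower bounds for random targets when the design may be chosen after the target. Theorem 1 shows how much changes when the design comes first. Chandrasekaran, Meka and Stavropoulos (2025) use the same order of quantifiers for sparse linear regression with a random support. Here the support is adversarial, and the dependence on it is nonlinear.

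Three of our tools have clear precedents. Greedily separating pairs with different outcomes goes back to Almuallim and Dietterich (1994). Controlling adaptivity by the length of a transcript is a standard device (Dwork et al., 2015). Lemma 2 is the polynomial proof of the Sauer–Shelah lemma (Smolensky, 1997), with the coefficients tracked. Our contribution is the energy-preserving search and its reduction of the problem to a set of small VC dimension.

## 8. Discussion

Under the Bayesian model behind Rashomon partitions, dependence among features does not force exhaustive search. For any fixed design, the fraction of sign patterns that need time beyond $Q^{O(t)}$ is doubly exponentially small in $t$.

The result has limits. The output is a list of rules followed by a polynomial. It is not a permissible partition, and we do not enumerate the Rashomon set or recover $S$, which an arbitrary design need not identify. The sample size is of the same order as the running time, and the constants are impractical. The proof also uses constant noise variance and independent symmetric signs. Heteroskedastic outcomes, correlated pool means and general decision trees are not covered.

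## References

- Almuallim, H. and Dietterich, T. (1994). Learning Boolean concepts in the presence of many irrelevant features. *Artificial Intelligence*.
- Angluin, D., Eisenstat, D., Kontorovich, L. and Reyzin, L. (2010). Lower bounds on learning random structures with statistical queries. *ALT*.
- Blum, A., Furst, M., Jackson, J., Kearns, M., Mansour, Y. and Rudich, S. (1994). Weakly learning DNF and characterizing statistical query learning using Fourier analysis. *STOC*.
- Blum, A. and Langley, P. (1997). Selection of relevant features and examples in machine learning. *Artificial Intelligence*.
- Chandrasekaran, G. and Klivans, A. (2025). Learning juntas under Markov random fields. arXiv:2506.00764.
- Chandrasekaran, G., Meka, R. and Stavropoulos, K. (2025). Sparse linear regression is easy on random supports. arXiv:2511.06211.
- Dwork, C., Feldman, V., Hardt, M., Pitassi, T., Reingold, O. and Roth, A. (2015). Generalization in adaptive data analysis and holdout reuse. *NeurIPS*.
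- Jackson, J. and Servedio, R. (2005). Learning random log-depth decision trees under uniform distribution. *SIAM Journal on Computing*.
- Kalai, A., Samorodnitsky, A. and Teng, S.-H. (2009). Learning and smoothed analysis. *FOCS*.
- Kalai, A. and Teng, S.-H. (2008). Decision trees are PAC-learnable from most product distributions: a smoothed analysis. arXiv:0812.0933.
- Mossel, E., O'Donnell, R. and Servedio, R. (2004). Learning functions of $k$ relevant variables. *Journal of Computer and System Sciences*.
- Smolensky, R. (1997). Well-known bound for the VC-dimension made easy. *Computational Complexity*.
- Valiant, G. (2015). Finding correlations in subquadratic time, with applications to learning parities and the closest pair problem. *Journal of the ACM*.
- Vardi, G. (2026). Hardness of learning juntas and decision trees from subexponential LWE. arXiv:2611.41514.
- Venkateswaran, A., Sankar, A., Chandrasekhar, A. G. and McCormick, T. H. (2024). Robustly estimating heterogeneity in factorial data using Rashomon Partitions. arXiv:2404.02141.

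## Appendix A. The effect of a split

**Proof of Lemma 1.** *Part 1.* For independent copies $X,X'$,
$$I(U,A)=\tfrac12\,\mathbb E\big[(f(X)-f(X'))^2\,\mathbf 1\{X,X'\in U,\ X_A=X'_A\}\big].$$
Every contributing pair differs on some $j\in S$. Hence one such $j$ accounts for at least a $1/k$ share of the expectation. Adding it to $A$ removes that share.

*Part 2.* Form $s'$ from $s$ by reversing the signs of all pools with $\pi_j=1$. Then $s'$ has the same law as $s$. Split a cell $C$ into $C_0$ and $C_1$ according to $x_j$. We have
$$\nu_s(C)=\nu_s(C_0)+\nu_s(C_1),\qquad \nu_{s'}(C)=\nu_s(C_0)-\nu_s(C_1).$$
Squaring and summing over cells gives
$$Z_s(U,A+j)=\tfrac12\big(Z_s(U,A)+Z_{s'}(U,A)\big).$$
Apply concavity and take expectations.

*Part 3.* The variable $\nu(U)$ is a Rademacher sum with second moment $c(U)$ and fourth moment at most $3c(U)^2$. The Paley–Zygmund inequality gives $\Pr(\nu(U)^2\ge c(U)/2)\ge1/12$. □

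## Appendix B. Analysis of the search

### B.1. Accuracy of the estimates.

Cells removed in one run are disjoint and have empirical mass at least $\theta$, so there are at most $1/\theta$ of them. Every region the algorithm examines is therefore a subcube with at most $1/\theta$ subcubes deleted. The class $\mathcal R$ of such regions has $\log|\mathcal R|=O(N/\theta)$.

Put $\xi=\eta/(5B)$. Let $\mathcal E$ be the event that $\hat p,\hat\nu,\hat e$ are within $\xi$ of $p,\nu,e$ on all of $\mathcal R$. The summands are sub-exponential with norm $O(B^2)$. Bernstein's inequality and a union bound give $\Pr(\mathcal E^c\mid s)\le\epsilon/3$ with
$$n=O\big(B^4\xi^{-2}(N/\theta+\log(3/\epsilon))\big)=Q^{O(t)}.$$

On $\mathcal E$, the sample mean of $Y^2$ is at most $\sigma^2+1+\xi\le4B^2$. For disjoint cells it follows that $\sum|\hat\nu(C)|\le2B$. Also $\sum|\nu(C)|$, $\sum e(C)$ and $\sum\hat p(C)$ are at most one. Consequently $|\hat Z-Z|\le3B\xi$ and $|\hat Z^+-Z^+|\le2\xi$. Thus
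$$|\hat Z-Z|,\quad|\hat Z^+-Z^+|,\quad|\hat I-I|\ \le\ \eta\tag{2}$$
for every region and feature set examined.

### B.2. Typical signs.

Condition on the sample values $(X_i,W_i)$. The signs remain independent and uniform.

Fix $T\subseteq S$ of size $t$ and a sequence $\omega$ of at most $JPL$ features. Replay Algorithm 1 with the choices in Step 1 dictated by $\omega$, ignoring admissibility. Steps 2 and 3 use only $X_i$ and $Y_i^2=W_i^2$. Hence the regions, the removed cells and the active strata of the replay do not depend on the signs.

We attach two kinds of sums to the replay. The first is the current score
$$G(A)=\sum_{b\ \mathrm{active}}\phi_\lambda(Z(U_b,A)).$$
When $\omega$ ends at a phase boundary, we include both the final score of that phase and the initial score of the next.

The second is defined when $\omega$ completes an epoch. Let $U^0$ be the region at the start of that epoch. Let $r_b$ be the sum of $\nu(C)^2$ over the cells removed from stratum $b$ during it. Put
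$$F=\#\{b:\ c(U_b^0)\le2\lambda,\ \ r_b\ge(K-1)\lambda\}.$$
By (1), $\mathbb E_sr_b\le c(U_b^0)$. Markov's inequality then gives $\mathbb E_sF\le2m/(K-1)$.

Each of $G$ and $F$ is a sum of at most $m$ variables in $[0,1]$. These variables are independent, since the term for $b$ uses only the signs of pools with $\pi_T=b$. Put
$$\Delta=\frac{m}{600LJ}.$$
Let $\mathcal S$ be the event that, for all $T\subseteq S$ of size $t$ and all $\omega$,
$$|G-\mathbb E_sG|\le\Delta,\qquad F\le\frac{2m}{K-1}+\Delta.\tag{3}$$
Hoeffding's inequality gives
$$\Pr(\mathcal S^c)\le5N^t(N+1)^{JPL}\exp(-2\Delta^2/m).$$

Now $k\le\ell$ and $J=O(t\ell)$, so both $(LJ)^2$ and the logarithm of the prefactor are $O(t^4\ell^6)$. We also have $\ell^6\le m^{1/5}$. For large $Q_0$, it follows that $\Delta\ge1$ and
$$\Pr(\mathcal S^c)\le\exp(m^{1/4}-m^{3/4})\le(\epsilon/3)e^{-\sqrt m}.$$
Because (3) holds for every $\omega$, it applies to the choices the algorithm makes and to every one-feature alternative to them.

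### B.3. Progress.

**Proof of Proposition 1.** The probability bounds were proved above.

*Part 1.* By (2), the feature in Lemma 1(1) is admissible, so no run aborts. Every admissible feature satisfies
$$I(U,T\cup A+j)\le(1-1/k)I(U,T\cup A)+4\eta .$$
Initially $I\le1$, and $(1-1/k)^L\le e^{-3J}\le\eta$. At the end of Step 1, therefore,
$$I(U,T\cup A)\le5k\eta.\tag{4}$$

A removed cell has $p(C)\ge\theta/2$. Since $|\nu(C)|\le p(C)$, its prediction differs from $\nu(C)/p(C)$ by at most $2\eta/\theta$. The squared error contributed by one phase is thus at most
$$\frac{10k\eta}{\theta}+\frac{4\eta^2}{\theta^2}=40kP\tau^2+64P^2\tau^4 .$$
There are $JP$ phases. Since $k,J,P\le Q$ and $\tau\le Q^{-4t-8}$, the total is at most $\epsilon/(2N^t)$.

*Part 2.* Fix $T\subseteq S$ and an epoch with scale $\lambda$. Call stratum $b$ *large* when $c(U_b)\ge\lambda$. We bound the number of large strata at the end of the epoch, treating active and deactivated strata separately.

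**Active strata.** By (2), $|\hat G-G|\le m\eta/\lambda\le1\le\Delta$. Consider a greedy step that chooses $j$, and let $z\in S$ be the admissible feature from Lemma 1(1). By (3) and Lemma 1(2), applied to the fixed replay,
$$G(A+j)\ \ge\ G(A+z)-2\Delta\ \ge\ \mathbb E_sG(A+z)-3\Delta\ \ge\ \mathbb E_sG(A)-3\Delta\ \ge\ G(A)-4\Delta .$$

Suppose that $u$ strata are active and large at the start of a phase. Lemma 1(3) and (3) give $G(\emptyset)\ge u/24-\Delta$. After $L$ steps,
$$G(A)\ge u/24-(4L+1)\Delta .$$
Since $Z^+\ge Z$, inequality (2) shows that the counters increase in total by at least
$$G(A)-\Delta\ge u/24-6L\Delta .$$

No counter exceeds $K+1$, and $u$ cannot increase during the epoch. Summing over the $P$ phases, the number of active large strata at the end is at most
$$24\Big(\frac{(K+1)m}{P}+6L\Delta\Big).\tag{5}$$

**Deactivated strata.** In any phase, the cells that are not removed have mass at most $\theta+\eta$. Their total energy is therefore at most $\theta+\eta$. By (2) and (4),
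$$\hat Z^+(U_b,A)\le\sum_{\substack{C\subseteq U_b\\ \text{removed}}}\nu(C)^2+\theta+(5k+2)\eta .$$
We have $P(\theta+(5k+2)\eta)\le\tau\le\lambda$. Summing over phases gives $g_b\le r_b/\lambda+1$.

A deactivated stratum thus has $r_b\ge(K-1)\lambda$. Among strata that began the epoch with $c(U_b)\le2\lambda$, the number deactivated is at most
$$F\le\frac{2m}{K-1}+\Delta.\tag{6}$$

**Conclusion.** Add (5) and (6). The number of strata that begin the epoch with $c\le2\lambda$ and end it with $c\ge\lambda$ is at most
$$\frac{24m}{100J}+\frac{m}{4J}+145L\Delta\ <\ \frac mJ .$$
All $m$ strata start with $c\le1$, and there are $J$ epochs. Some stratum therefore ends every epoch with $c<\lambda$. It finishes with $c<2^{-J}=\tau$. □

## Appendix C. Completing the predictor

**Proof of Lemma 2.** Let $T\subseteq S$ have size $t$, and let $b$ be a pattern that $\mathcal B$ misses on $T$. On $\mathcal B$,
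$$0=2^t\,\mathbf 1\{x_T=b\}=\sum_{T'\subseteq T}\chi_{T'}(b)\chi_{T'}(x).$$
Hence $\chi_T$ is a signed sum of fewer than $2^t$ characters of proper subsets of $T$.

For $T\subseteq A\subseteq S$, multiply this identity by $\chi_{A\setminus T}$. This writes $\chi_A$, on $\mathcal B$, as a signed sum of fewer than $2^t$ characters of proper subsets of $A$. By induction on $|A|$, each $\chi_A$ agrees on $\mathcal B$ with a polynomial of degree less than $t$ and coefficient $\ell_1$ norm at most $2^{t|A|}$.

A function $\{0,1\}^S\to[-1,1]$ has at most $2^k$ Fourier coefficients, each of absolute value at most one. The resulting norm is at most $2^{k(t+1)}$. □

**Proof of Theorem 1.** Call $s$ exceptional if $\Pr(\mathcal S^c\mid s)>\epsilon/3$. By Proposition 1 and Markov's inequality, exceptional sign vectors have probability at most $e^{-\sqrt m}=\exp(-2^{t/2})$. Fix any other $s$. Then $\mathcal E\cap\mathcal S$ has probability at least $1-2\epsilon/3$, and we work on this event.

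There are at most $N^t$ runs. By Proposition 1(1), the squared error of $h$ outside $V$ is at most $\epsilon/2$.

Define
$$\mathcal B=\{\pi:\ p(V\cap\pi)>\sqrt\tau/\rho\}.$$
For each $T\subseteq S$ of size $t$, take the stratum $b$ from Proposition 1(2). Every pool with $\pi_T=b$ satisfies
$$\rho^2p(V\cap\pi)^2\le c(U_b^T)\le\tau .$$
So $\mathcal B$ misses the pattern $b$ on $T$. If $|S|<t$, the hypothesis of Lemma 2 holds vacuously. In either case, Lemma 2 gives $g\in\mathcal G$ that equals $f$ on the pools in $\mathcal B$.

The other pools have total mass at most $2^k\sqrt\tau/\rho$ in $V$. Using $\Gamma\le Q^{t+1}$ and $2^k/\rho\le\epsilon Q$, we obtain
$$\mathbb E[(g-f)^2\mathbf 1_V]\le(\Gamma+1)^2\,\frac{2^k\sqrt\tau}{\rho}\le\frac{4\epsilon}{Q}\le\frac\epsilon4 .$$

A fresh sample of size $Q^{O(t)}$ estimates all the moments $\mathbb E[\chi_A\chi_{A'}\mathbf 1_V]$ and $\mathbb E[Y\chi_A\mathbf 1_V]$, for $|A|,|A'|<t$, to within $\epsilon/(48\Gamma^2)$. This fails with probability at most $\epsilon/3$. The objective $\mathbb E[(g^2-2Yg)\mathbf 1_V]$ is then estimated to within $\epsilon/16$, uniformly over $\mathcal G$. It differs from $\mathbb E[(g-f)^2\mathbf 1_V]$ by a constant.

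The empirical objective is a convex quadratic on an $\ell_1$ ball of radius $\Gamma$, in dimension at most $(N+1)^t$. The Frank–Wolfe method minimizes it to accuracy $\epsilon/8$ in $O(\Gamma^2/\epsilon)$ iterations. Hence $\mathbb E[(\hat g-f)^2\mathbf 1_V]\le\epsilon/2$, and the total error is at most $\epsilon$.

Finally, each run makes $JPL$ greedy choices among $N$ features. Evaluating a choice involves only cells that contain sample points, so it takes time polynomial in $n$ and $N$. The total cost is $Q^{O(t)}$. □

**Proof of Corollary 1.** For noise rate $\alpha$, take $a_\pi=1-2\alpha$, $W\in\{-1,1\}$ and $B=2$. Apply Theorem 1 with $\epsilon=(1-2\alpha)^2/N$ and the smallest allowed $t$. Then $2^{t/2}\ge\ell^{15}$. Every point that $\operatorname{sign}(h)$ misclassifies has $(h-f)^2\ge(1-2\alpha)^2$. □

**Proof of Corollary 2.** Use the $M(R-1)$ threshold indicators as binary features, together with one constant feature. Let $S$ consist of the constant feature and the thresholds at which the partition cuts. At most $\log_2H$ of the original features are cut, so $|S|\le1+(R-1)\log_2H$. The feasible patterns on $S$ are exactly the pools of the partition. Give the infeasible patterns magnitude one and independent signs.

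Put $z=\sqrt{2\log(8H/\epsilon)}$. With probability at least $1-\epsilon/2$, all pool means have magnitude between $\epsilon\sqrt v/(4H)$ and $z$. Conditional on the magnitudes, the signs are independent and uniform. After dividing $Y$ by $z$, Definition 2 holds with $\rho=\epsilon\sqrt v/(4Hz)$ and $B=O(1+\sigma)$.

Apply Theorem 1 with accuracy $\epsilon/(4z^2)$ and the smallest allowed $t$. The exceptional signs and the sampling error each contribute at most $\epsilon/4$ to the failure probability. For fixed $R$, we have $Q=Q'^{\,O(1)}$. □

## Appendix D. Lower bounds

**Proof of Proposition 2.** Sparse noisy parity has regression function $0.8\chi_{S_0}$ and fits Definition 2 for one particular choice of signs. A predictor $h$ with squared error at most $1/100$ reveals $S_0$. Indeed, clip $h$ to $[-1,1]$ and let $X^{\oplus j}$ be $X$ with feature $j$ flipped. The $L^2$ norm of $h(X)-h(X^{\oplus j})$ is at most $0.2$ for $j\notin S_0$ and at least $1.4$ for $j\in S_0$. Sampling distinguishes these cases.

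*Part 1.* Take a parity instance with $r=\lfloor t/2\rfloor$. Append $k-r$ constant features and include them in $S$. The signs on the $2^r$ pools of positive mass form the parity with probability
$$2^{-2^r}>\exp(-2^{t/2}).$$
So some sign vector that produces the parity instance is not exceptional. The algorithm solves that instance, and therefore takes time $N^{\Omega(t)}$.

*Part 2.* Fix a constant $r$ and put $q=4\cdot2^{2^r}$. Use $q$ blocks of $N_0$ features each, together with $\log_2q$ uniform selector bits. The selected block is uniform, and all other blocks are zero. Let $S$ contain the selector bits and an independent, uniformly random $r$-subset of each block. Each block then has its own random table of $2^r$ signs. With probability at least $1-e^{-4}$, some table is the parity.

Given a parity instance on $N_0$ features, draw all the tables. Simulate each parity block from the instance, using an independent random permutation of its coordinates. Simulate each other block directly, using a random $r$-subset and noise rate $1/10$. The set $S$ is independent of the signs, so this reproduces the model exactly.

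Run the supposed algorithm with $\epsilon=1/(100q)$. With probability at least $3/4-e^{-4}>2/3$, a parity block exists and the predictor has error at most $1/100$ within it. This reveals $S_0$. Since $Q=O_r(N_0)$, the running time is $O_r(N_0^C)$ with $C$ independent of $r$. For large $r$, this contradicts the conjecture. □
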